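\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}[1]{\overline{#1}}
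\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\e}{e}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Fibonacci bounds on the regularity of ideals]{Fibonacci bounds on the Castelnuovo-Mumford regularity of ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the power of two in the doubly exponential bounds for Castelnuovo-Mumford regularity can be replaced by a Fibonacci number. In particular, an ideal generated in degree at most $D$ in $n\geq 4$ variables has regularity at most $(2D)^{F_{n-1}}$. Our bounds have the optimal order of growth in $D$ in dimensions two and three and, over $\CC$, in six variables. We also give new lower bounds in a large number of variables.
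\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a homogeneous ideal of $S=\kk[x_1,\ldots,x_n]$, generated in degree at most $D$, and set $d=\dim(S/I)$ and $h=\Ht(I)$. We study how large the Castelnuovo-Mumford regularity of $I$ can be in terms of these data.

The classical estimate $\reg(I)\leq(2D)^{2^{n-2}}$ is due to Galligo \cite{Gal} and Giusti \cite{Giu} in characteristic zero, and to Caviglia and Sbarra \cite{CS} in general. For $d\geq2$, Chardin, Fall and Nagel \cite[Example 3.6]{CFN} proved that $\reg(I)\leq[(h+1)D^{h+1}]^{2^{d-2}}$. Caviglia and De Stefani \cite[Theorem A]{CDS} then obtained
\begin{equation}\label{eq CDS}
\reg(S/I)\leq\left[(D+c-1)(D^h-\e(S/I)+1)\right]^{2^{d-2}}.
\end{equation}
Here $\e(S/I)$ is the multiplicity, and $c=\HF(S/(I+(y_1,\ldots,y_{d-1}));D)$ for a linear system of parameters $y_1,\ldots,y_d$. In all the general regularity bounds that we know of, each additional dimension squares the estimate. For the degrees of first syzygies, Lazard \cite{Laz77,Laz92} did better, with an exponent of order $(\sqrt3)^n$.

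The main point of this article is that the squaring can be avoided. We regard $S/I$ as a module, usually not finitely generated, over the subring generated by $t$ general linear forms. Its relations over this subring control the degrees of its relations over a subring with \emph{two} fewer variables (Theorem \ref{THM two steps}). This leads to the recursion of the Fibonacci numbers, which we index by $F_{-1}=1$, $F_0=0$ and $F_{i+1}=F_i+F_{i-1}$.

\begin{theoremx}(Theorem \ref{THM main})\label{THMX A}
Let $\kk$ be an infinite field and $I\ne0$. With the notation above, assume that $d\geq2$. Then
\begin{enumerate}[(1)]
\item $\reg(S/I)<\left[2(D+c-1)(D^h-\e(S/I)+2)\right]^{F_{d-1}}$;
\item $\reg(S/I)<\left[(h+1)D^h\right]^{F_{d-1}}D^{F_{d-2}}$ if $h\geq2$.
\end{enumerate}
\end{theoremx}

It follows that $\reg(I)\leq(2D)^{F_{n-1}}$ for all $n\geq4$ (Corollary \ref{Cor ideals}). A version for modules (Corollary \ref{Cor modules}) also lowers the base $\sqrt3$ of Lazard's exponent to the golden ratio.

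Doubly exponential growth is forced by the examples of Mayr and Meyer \cite{MM}. The best asymptotic lower bound that we know of is Yap's \cite{Yap}, whose exponent is roughly $2^{n/2}$ (see also \cite{MR}). In dimension two, ideals with regularity of order $D^h$ were found by Caviglia \cite{Cav}, Chardin and D'Cruz \cite{CD}, and Chardin and Fall \cite{CF}, while the upper bounds above have order $D^{h+1}$. Theorem \ref{THMX A} closes this gap, and it is sharp in further cases.

\begin{theoremx}(Theorems \ref{THM lower} and \ref{THM six})\label{THMX B}
Fix $h,d\geq2$. Let $r_{h,d}(D)$ be the largest regularity of an ideal of height $h$ in $h+d$ variables that is generated in degree at most $D$. As $D\to\infty$, the following hold up to positive constant factors.
\begin{enumerate}[(1)]
\item $r_{h,2}(D)$ grows like $D^h$, and $r_{h,3}(D)$ grows like $D^{h+1}$.
\item If $\kk=\CC$, then $r_{2,4}(D)$ grows like $D^5$.
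\item $r_{h,d}(D)$ grows at least like $D^{h\cdot3^{\lfloor(d-2)/3\rfloor}}$.
\end{enumerate}
\end{theoremx}

The table lists the exponents of $D$ for arbitrary ideals in $n$ variables over $\CC$.
\[
\begin{array}{l|ccccccc}
n&4&5&6&7&8&9&10\\ \hline
\text{upper bound of \cite{CFN}}&3&6&12&24&48&96&192\\
\text{new upper bound}&2&3&5&8&13&21&34\\
\text{lower bound}&2&3&5&6&9&12&18
\end{array}
\]
We do not determine the optimal exponent for $n\geq7$. Its rate of exponential growth in $n$, previously confined between $\sqrt2$ and $2$, lies between $\sqrt[3]{3}\approx1.442$ and $(1+\sqrt5)/2\approx1.618$.

\section{Fibonacci upper bounds on the regularity} \label{Section upper}

Regularity does not change under field extensions, so we take $\kk$ to be infinite. We write $\m$ for the graded maximal ideal of $S$ and $\ell(-)$ for length. Let $M$ be a finitely generated graded $S$-module, generated in non-negative degrees. Fix linear forms $y_1,\ldots,y_n$ which generate $\m$, and set $M^{(t)}=M/(y_1,\ldots,y_t)M$. We assume that the sequence is filter regular, that is, each $0:_{M^{(t-1)}}y_t$ has finite length. A general choice has this property.

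The exact sequences of Koszul homology
\begin{equation}\label{eq Koszul}
H_1(y_1,\ldots,y_{t-1};M)\longrightarrow H_1(y_1,\ldots,y_t;M)\longrightarrow(0:_{M^{(t-1)}}y_t)(-1)\longrightarrow0
\end{equation}
show inductively that each $H_1(y_1,\ldots,y_t;M)$ has finite length.

\begin{notation}
For $1\leq t\leq n$ we set $\rho_t=\ell(0:_{M^{(t-1)}}y_t)$. We let $\tau_t$ be the least positive integer such that $H_1(y_1,\ldots,y_t;M)$ vanishes in all degrees greater than $\tau_t$.
\end{notation}

By \cite[Proposition 20.20]{Eis}, the regularity of $M^{(s-1)}$ is the larger of those of $M^{(s)}$ and $0:_{M^{(s-1)}}y_s$. Together with \eqref{eq Koszul}, this gives
\begin{equation}\label{eq reg}
\reg(M)\leq\max\{\tau_1-1,\ldots,\tau_t-1,\reg(M^{(t)})\}\qquad\text{for all }t.
\end{equation}

We first interpret $\rho_t$ and $\tau_t$ as the rank and the degree of a matrix in $t$ variables.

\begin{lemma}\label{Lemma presentation}
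Let $2\leq t\leq n$ and $P=\kk[y_1,\ldots,y_t]$. There is a graded map $\varphi\colon G_1\to G_0$ of free $P$-modules of finite rank, with cokernel $N$, such that:
\begin{enumerate}[(i)]
\item $M$ is the direct sum of $N$ and a free $P$-module, $G_0$ is generated in non-negative degrees, and $G_1$ is generated in degrees at most $\tau_t$;
\item $\pd(N_\p)\leq\Ht(\p)-s$ for every homogeneous prime $\p$ of $P$ with $(y_1,\ldots,y_s)\subseteq\p\subsetneq(y_1,\ldots,y_t)$;
\item $\varphi$ has rank $\rho_t$.
\end{enumerate}
Moreover, $\rho_{t-1}\leq\rho_t\tau_t$.
\end{lemma}

\begin{proof}
Since $M$ is bounded below, it has a minimal graded free presentation over $P$. Its relations correspond to a basis of $\Tor_1^P(M,\kk)=H_1(y_1,\ldots,y_t;M)$. Hence they are finite in number, have degree at most $\tau_t$, and involve only finitely many generators. Splitting off the other generators gives (i).

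The module $H_1(y_1,\ldots,y_s;N)=H_1(y_1,\ldots,y_s;M)$ is finite dimensional, so it vanishes at $\p$. If $N_\p\neq0$, then $y_1,\ldots,y_s$ is therefore regular on $N_\p$, and (ii) follows from the Auslander-Buchsbaum formula.

By (ii), $N$ is free at the prime $(y_1,\ldots,y_{t-1})$. Thus the rank $\rho$ of $\varphi$ does not drop modulo this prime. The reduced matrix has entries in $y_t\kk[y_t]$, and it presents $M^{(t-1)}$ over $\kk[y_t]$ up to a free summand. So the $y_t$-torsion of $M^{(t-1)}$ is a direct sum of $\rho$ nonzero cyclic modules, each of length at most $\tau_t$. This proves that $\rho=\rho_t$, and that $\ell(H^0_\m(M^{(t-1)}))\leq\rho_t\tau_t$.

Finally, let $L=H^0_\m(M^{(t-2)})$. Then $\rho_{t-1}=\ell(0:_Ly_{t-1})=\ell(L/y_{t-1}L)$. As $y_{t-1}$ is regular on $M^{(t-2)}/L$, the module $L/y_{t-1}L$ embeds in $H^0_\m(M^{(t-1)})$.
\end{proof}

The case $j=2$ of the next theorem is the source of our improvement. The proof uses the syzygies given by Cramer's rule with their common factor removed, an idea found in Lazard's work \cite{Laz77}. It combines them with the method of nearly exact complexes from \cite{GLP} and \cite[Lemma 2.2]{CFN}.

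\begin{theorem}\label{THM two steps}
Let $j\in\{1,2\}$ and $j<t\leq n$. Then $H_1(y_1,\ldots,y_{t-j};M)$ vanishes in degrees greater than $(\rho_t+j)\tau_t-j$. In particular, $\tau_{t-j}\leq(\rho_t+2)\tau_t$.
\end{theorem}

\begin{proof}
We use the notation of Lemma \ref{Lemma presentation}, and write $\rho=\rho_t$, $\tau=\tau_t$ and $U=\im(\varphi)$. If $\rho=0$ then $M$ is free over $P$, so we may assume that $\rho>0$.

Since $P$ is factorial, $(\bigwedge^\rho U)^{**}\cong P(-a)$ for some $a$. The inclusion $U\subseteq G_0$ induces a nonzero graded map $P(-a)\to\bigwedge^\rho G_0$, so $a\geq0$. Let $b\colon\bigwedge^\rho G_1\to P(-a)$ be the natural map, and define
\[
\kappa\colon\Big(\textstyle\bigwedge^{\rho+1}G_1\Big)(a)\to G_1,\qquad
g_0\wedge\cdots\wedge g_\rho\mapsto\displaystyle\sum_{i=0}^\rho(-1)^i\,b(g_0\wedge\cdots\wedge\widehat{g_i}\wedge\cdots\wedge g_\rho)\,g_i .
\]
Suppose that $U_\p$ is free, and split $(G_1)_\p=Z\oplus U_\p$ with $Z=\ker(\varphi_\p)$. Up to a unit, $\kappa_\p$ is then the projection onto the summand $Z\otimes\bigwedge^\rho U_\p\cong Z$. Hence $\im(\kappa_\p)=\ker(\varphi_\p)$. Taking $\p=0$ shows that $\varphi\kappa=0$.

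Let $\q=(y_1,\ldots,y_{t-j})$, and denote reduction modulo $\q$ by a bar. Then $\ov P$ is a polynomial ring in $j$ variables, and we write $H^i(-)$ for local cohomology at its graded maximal ideal. The module to be bounded is $\Tor_1^P(N,\ov P)$, the quotient of $\ker(\ov\varphi)$ by the image of $\ker(\varphi)$. It is thus a quotient of
\[
H=\ker(\ov\varphi)/\im(\ov\kappa).
\]
Let $\p\supseteq\q$ be a homogeneous prime which is not maximal. Lemma \ref{Lemma presentation}(ii) gives $\pd(N_\p)\leq1$, so $U_\p$ is free and $H_\p=\Tor_1^P(N,\ov P)_\p=0$. Therefore $H$ has finite length. Since $\ker(\ov\varphi)$ is torsion-free, we obtain an injection
\[
H\hookrightarrow H^1(\im(\ov\kappa)).
\]

Let $C_2$ be the source of $\ov\kappa$, a free module generated in degrees at most $(\rho+1)\tau$. If $j=1$, then $H^1(\im(\ov\kappa))$ is a quotient of $H^1(C_2)$, which vanishes in degrees greater than $(\rho+1)\tau-1$. This settles the first case.

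If $j=2$, then $H^1(C_2)=0$, so $H^1(\im(\ov\kappa))$ embeds in $H^2(\ker(\ov\kappa))$. Contraction with the image of $\ov\varphi^{\,*}$ defines a map
\[
\psi\colon C_3=\Big(\textstyle\bigwedge^{\rho+2}\ov G_1\otimes\ov G_0^{\,*}\Big)(a)\longrightarrow C_2 .
\]
We compute its image over the fraction field of $\ov P$. By Lemma \ref{Lemma presentation}(ii), $N_\q$ is free. Hence over this field $\ov G_1=\ov Z\oplus\ov U$, where $\ov U$ has dimension $\rho$ and injects into $\ov G_0$. The image of $\ov\varphi^{\,*}$ is then $\ov U^*$, and both $\im(\psi)$ and $\ker(\ov\kappa)$ become
\[
\bigoplus_{i\geq2}\textstyle\bigwedge^i\ov Z\otimes\bigwedge^{\rho+1-i}\ov U .
\]
It follows that $\ov\kappa\psi=0$, and that $\ker(\ov\kappa)/\im(\psi)$ has dimension at most one. Thus $H^2(C_3)$ maps onto $H^2(\ker(\ov\kappa))$. As $C_3$ is generated in degrees at most $(\rho+2)\tau$, the module $H^2(C_3)$ vanishes in degrees greater than $(\rho+2)\tau-2$.
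\end{proof}

\begin{proposition}\label{Prop recursion}
Let $2\leq t\leq n$, and let $\Gamma\leq\Theta$ be integers such that
\[
(\rho_t+2)\tau_t\leq\Theta\qquad\text{and}\qquad\max\{\tau_{t-1},\tau_t,\reg(M^{(t)})+1\}\leq\Gamma .
\]
Then $\reg(M)<\Theta^{F_{t-2}}\Gamma^{F_{t-3}}$.
\end{proposition}

\begin{proof}
Set $\beta_{t+1}=\Gamma$, $\beta_t=\Theta$, and $\beta_s=\beta_{s+1}\beta_{s+2}$ for $s<t$. Then $\beta_{s+1}\leq\beta_s$ and $\beta_{t-i}=\Theta^{F_{i+1}}\Gamma^{F_i}$. We prove by descending induction that, for $1\leq s<t$,
\[
\tau_s\leq\beta_{s+2}\qquad\text{and}\qquad(\rho_s+2)\tau_s\leq\beta_s .
\]
The first inequality is a hypothesis if $s=t-1$. Otherwise Theorem \ref{THM two steps} gives $\tau_s\leq(\rho_{s+2}+2)\tau_{s+2}\leq\beta_{s+2}$. By Lemma \ref{Lemma presentation} we also have $\rho_s+2\leq(\rho_{s+1}+2)\tau_{s+1}\leq\beta_{s+1}$. Multiplying these two estimates gives the second inequality. Now \eqref{eq reg} yields $\reg(M)<\beta_3$.
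\end{proof}

It remains to find starting values for the recursion when $M=R=S/I$.

\begin{lemma}\label{Lemma start}
Let $I$ be generated in degree at most $D$. Let $t\geq1$ be such that $R^{(t)}$ is Artinian, and set $m=n-t$ and $r=\reg(R^{(t)})$. Then $\ell(R^{(t)})\leq D^m$, $r\leq m(D-1)$, and
\[
\tau_t\leq\min\{D+m(D-1),\ r+\max\{D,r+2\}\}.
\]
\end{lemma}

\begin{proof}
Let $\q=(y_1,\ldots,y_t)$. Choose an ideal $J\subseteq I$ generated by $m$ forms of degree $D$, with $J+\q$ primary to $\m$. The complete intersection $S/(J+\q)$ has length $D^m$ and top degree $m(D-1)$, which gives the first two claims.

The sequence $y_1,\ldots,y_t$ is regular on $S/J$, so $H=H_1(y_1,\ldots,y_t;R)$ embeds in $(I/J)\otimes_SS/\q$. This is a module over $S/(J+\q)$ generated in degrees at most $D$. Hence $\tau_t\leq D+m(D-1)$.

On the other hand, $H=(I\cap\q)/\q I$ is an $R^{(t)}$-module. It is a quotient of the module of syzygies, over $S/\q$, of the images of the generators of $I$. These syzygies are generated in degrees at most $\max\{D,r+2\}$, and $R^{(t)}$ vanishes above degree $r$. This gives the other bound on $\tau_t$.
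\end{proof}

\begin{theorem}\label{THM main}
Let $I\neq0$ be a homogeneous ideal of height $h$, generated in degree at most $D$, such that $R=S/I$ has dimension $d\geq2$. Let $y_1,\ldots,y_d$ be a linear system of parameters of $R$, and $c=\HF(R/(y_1,\ldots,y_{d-1});D)$. Then
\begin{enumerate}[(1)]
\item $\reg(R)<\left[2(D+c-1)(D^h-\e(R)+2)\right]^{F_{d-1}}$;
\item $\reg(R)<\left[(h+1)D^h\right]^{F_{d-1}}D^{F_{d-2}}$ if $h\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By semicontinuity, passing to general linear forms does not increase $c$. We may therefore assume that $y_1,\ldots,y_d$ begins a filter regular sequence $y_1,\ldots,y_n$ as above. The ring $R^{(d-1)}$ has dimension one and multiplicity $\e(R)$, so
\[
\rho_d=\ell(R^{(d)})-\e(R)\leq D^h-\e(R).
\]
In both parts we apply Proposition \ref{Prop recursion} with $t=d$, and use $F_{d-2}+F_{d-3}=F_{d-1}$.

(1) Since $y_d^D\neq0$ in $R^{(d-1)}$, we have $\HF(R^{(d)};D)\leq c-1$. By \cite[Theorem 2.1]{CDS}, a ring $S/I'$ of dimension at most one, with $I'$ generated in degree at most $D$, has regularity at most $D+\HF(S/I';D)-1$. Hence $\reg(R^{(d)})\leq D+c-2$, and Lemma \ref{Lemma start} gives $\tau_d\leq2(D+c-1)$. Set
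\[
\Gamma=\Theta=2(D+c-1)(D^h-\e(R)+2).
\]
Then $(\rho_d+2)\tau_d\leq\Theta$, and $\tau_{d-1}\leq\Gamma$ by Theorem \ref{THM two steps} with $j=1$. The remaining hypotheses are clear.

(2) Set $\Gamma=(h+1)D^h$ and $\Theta=(h+1)D^{h+1}$. Lemma \ref{Lemma start} shows that $\tau_d$ and $\reg(R^{(d)})+1$ are at most $(h+1)D-h\leq\Gamma$. Since $(h+1)D-h\leq hD^h$, we also get
\[
(\rho_d+2)\tau_d\leq(D^h+1)\big((h+1)D-h\big)\leq\Theta .
\]
To bound $\tau_{d-1}$ we use one linear form beyond the system of parameters. As $R^{(d)}$ is Artinian, $\rho_{d+1}=\ell(R^{(d+1)})$. Lemma \ref{Lemma start} gives $\rho_{d+1}\leq D^{h-1}$ and $\tau_{d+1}\leq hD-h+1$. By Theorem \ref{THM two steps} with $j=2$,
\[
\tau_{d-1}\leq(D^{h-1}+2)(hD-h+1)\leq\Gamma .
\]
The last inequality is equivalent to $2h(D-1)+2\leq D^h+(h-1)D^{h-1}$. For $h=2$ this says that $(D-1)(D-2)\geq0$. For $h\geq3$ the right-hand side is at least $hD^2\geq2h(D-1)+h$.
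\end{proof}

\begin{remark}
Assume that $D\geq2$ and $d\geq3$, and exclude the case $\e(R)=D^h$, in which $R$ is a complete intersection. The bracket in (1) is then at most the square of the bracket in \eqref{eq CDS}, and $F_{d-1}\leq2^{d-3}$. So (1) implies \eqref{eq CDS}. For $d=2$ the gain comes from (2), which reads $\reg(I)\leq(h+1)D^h$.
\end{remark}

\begin{corollary}\label{Cor ideals}
If $n\geq4$ and $I\subseteq S$ is a homogeneous ideal generated in degree at most $D$, then $\reg(I)\leq(2D)^{F_{n-1}}$.
\end{corollary}

\begin{proof}
Factoring out the greatest common divisor of $I$ lowers $\reg(I)$ and $D$ by the same amount, so we may assume that $h\geq2$. If $d\leq1$, then $\reg(I)\leq n(D-1)+1$ by \cite[Theorem 3.5(i)]{CFN}, and this is at most $(2D)^{n-2}\leq(2D)^{F_{n-1}}$. If $d\geq2$, then Theorem \ref{THM main}(2) and $h+1\leq2^h$ give $\reg(I)\leq(2D)^{hF_{d-1}+F_{d-2}}$. Finally,
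\[
hF_{d-1}+F_{d-2}\leq F_{h+1}F_{d-1}+F_hF_{d-2}=F_{n-1}.\qedhere
\]
\end{proof}

\begin{corollary}\label{Cor modules}
Let $n\geq2$ and $\delta\geq1$. Suppose that $M$ has a presentation with $r$ generators, in which all generators and relations have degrees between $0$ and $\delta$. Then $\reg(M)<[(r+2)\delta]^{F_{n-1}}$.
\end{corollary}

\begin{proof}
We have $\rho_n\leq r$, $\tau_n\leq\delta$ and $\reg(M^{(n)})\leq\delta$. Theorem \ref{THM two steps} gives $\tau_{n-1}\leq(r+2)\delta$. Apply Proposition \ref{Prop recursion} with $t=n$ and $\Gamma=\Theta=(r+2)\delta$.
\end{proof}

\section{Lower bounds and sharpness} \label{Section lower}

In this section $n$ and $h\geq2$ are fixed, all objects depend on a large integer $D$, and the constants implied by $O(-)$ do not depend on $D$. Let $A=\kk[x_1,\ldots,x_{n-1}]$, where $n-1\geq h$. Polynomials in $A$ need not be homogeneous. Set $E=4nD$ and $Q=(x_1^E,\ldots,x_h^E)$.

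We call a submodule $V\subseteq A^p$ \emph{definable} if
\[
V=\{v\in A^p\mid\Phi\,(v,w)^{T}\equiv0 \bmod Q\ \text{ for some }w\},
\]
where the matrix $\Phi$ has $O(1)$ rows and columns, and entries of degree $O(D)$. This is a quantitative form of positive primitive definability in the model theory of modules.

\begin{lemma}\label{Lemma conversion}
Suppose that a definable module $V$ cannot be generated by vectors of degree less than $\nu$. Then $S=A[x_n]$ has a homogeneous ideal $I$ of height $h$, generated in degree $O(D)$, with $\reg(S/I)\geq\nu-O(D)$.
\end{lemma}

\begin{proof}
Let $\Phi$ have $g$ rows; we may assume that $g\geq2$. Use $x_n$ to homogenize all its entries to a common degree $O(D)$, and call the result $(\Phi_{ij})$. Let $W$ be the cokernel of this matrix over $S/QS$. Set $e_i=x_1^{(i-1)E}x_2^{(g-i)E}$ for $1\leq i\leq g$, and
\[
J=(e_1,\ldots,e_g,x_3^E,\ldots,x_h^E),\qquad J'=(x_1^E,x_2^E)^g+(x_3^E,\ldots,x_h^E).
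\]
Let $I$ be generated by $J'$ and the forms $\sum_i\Phi_{ij}e_i$. Its radical is $(x_1,\ldots,x_h)$.

Since $x_1^E,\ldots,x_h^E$ is a regular sequence, $J/J'$ is free over $S/QS$ with basis $e_1,\ldots,e_g$. Thus $J/I\cong W(-(g-1)E)$. As $\reg(S/J)=O(D)$, we get $\reg(W)\leq\reg(S/I)+O(D)$.

Over $S$, the module $W$ is presented by $(\Phi_{ij})$ together with the generators of $QS^g$. The syzygies of this matrix are generated in degrees at most $\max\{O(D),\reg(W)+2\}$. Setting $x_n=1$ and projecting to the first $p$ coordinates turns them into generators of $V$. Hence $\nu\leq\reg(S/I)+O(D)$.
\end{proof}

Let $\fa\supseteq Q$ be a definable ideal. We say that $f\in A$ is \emph{available} modulo $\fa$ if the module $\{(a,b)\mid b\equiv fa\bmod\fa\}$ is definable. Polynomials of degree $O(D)$ are available. Sums and products of $O(1)$ available elements are available, because intermediate results can be named by new unknowns. For the same reason, $O(1)$ linear congruences modulo $\fa$ with available coefficients, followed by a projection, give a definable module.

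The next lemma spends $k$ variables to raise an exponent to its $k$-th power. The idea of iterating such a step comes from \cite{MM,Yap}, and monomial curves were used to produce large regularity in \cite{CD,CF}.

\begin{lemma}\label{Lemma block}
Let $X$ be a set of variables, and suppose that the $B$-th power of every variable outside $X$ is available modulo $\fa=(X)+Q$. Let $y_1,\ldots,y_k,z$ be distinct variables outside $X$, with $k\geq2$. Assume either that $x_1,\ldots,x_h\in X$, or that $B=D$ and $x_1,\ldots,x_h$ are among the $y_i$. Then $z^{B^k}$ is available modulo $(X,y_1,\ldots,y_k)$.
\end{lemma}

\begin{proof}
Consider the ideals
\[
\fb=\big(y_2-z^By_1,\ \ y_1^By_{i+1}-y_1y_i^B\ \ (2\leq i<k)\big),\qquad
\p=\big(y_i-z^{B^{i-1}}y_1\ \ (2\leq i\leq k)\big).
\]
We have $\fb\subseteq\p$. We claim that $y_1^{(i-2)B}(y_i-z^{B^{i-1}}y_1)\in\fb$ for all $i$. This is clear for $i=2$. If it holds for $i$, then $y_1^{(i-2)B}(y_i^B-z^{B^i}y_1^B)\in\fb$. Multiplying the generator $y_1^By_{i+1}-y_1y_i^B$ by $y_1^{(i-2)B}$ now gives the claim for $i+1$. In particular, $y_1^{(k-2)B}\p\subseteq\fb$.

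The condition
\begin{equation}\label{eq block}
y_1^{(k-2)B}(y_k^Ba-y_1^Bb)\in\fa+\fb+\big(y_1^{(k-1)B+1}\big)
\end{equation}
involves only available elements, so it describes a definable set of pairs $(a,b)$. Modulo $\fb$, its left-hand side is $y_1^{(k-1)B}(z^{B^k}a-b)$. Hence \eqref{eq block} holds whenever $z^{B^k}a-b$ lies in $(X)+\p+(y_1)=(X,y_1,\ldots,y_k)$.

Conversely, $A/((X)+\p)$ is a polynomial ring having $y_1$ as a variable. Under either hypothesis, the image of $Q$ in this ring lies in $(y_1^{(k-1)B+1})$. So \eqref{eq block} forces $y_1$ to divide the image of $z^{B^k}a-b$.
\end{proof}

\begin{theorem}\label{THM lower}
Let $k_1\geq h$ and $k_2,\ldots,k_s\geq2$ satisfy $k_1+\cdots+k_s\leq n-2$. There is $\varepsilon>0$ such that $r_{h,n-h}(D)\geq\varepsilon D^{k_1\cdots k_s}$ for all large $D$.
\end{theorem}

\begin{proof}
Start from $X=\emptyset$ and $B=D$, and apply Lemma \ref{Lemma block} to consecutive blocks of $k_1,\ldots,k_s$ variables. At the end, $x_{n-1}^\nu$ is available modulo $(X)$, where $\nu=D^{k_1\cdots k_s}$ and $x_{n-1}\notin X$. The ideal $(X,x_{n-1}^\nu)$ is therefore definable, and it cannot be generated in degrees less than $\nu$. Apply Lemma \ref{Lemma conversion} and rescale $D$ by a constant.
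\end{proof}

Take $s=1$ with $k_1=h$ or $k_1=h+1$. Together with Theorem \ref{THM main}(2), this proves part (1) of Theorem \ref{THMX B}. Part (3) follows by taking $k_1=h$ and $k_2=\cdots=k_s=3$.

In six variables Theorem \ref{THM lower} only reaches $D^4$. The missing factor comes from the torsion points of an elliptic curve.

\begin{theorem}\label{THM six}
Let $\kk=\CC$. There is $\varepsilon>0$ such that $\varepsilon D^5\leq r_{2,4}(D)\leq9D^5$ for all large $D$.
\end{theorem}

\begin{proof}
The upper bound is Theorem \ref{THM main}(2). For the lower bound, let $h=2$ and $A=\CC[x_1,x_2,y_1,y_2,z]$. By Lemma \ref{Lemma conversion}, it suffices to find a definable module which needs a generator of degree at least a positive constant times $D^5$.

Let $\cE$ be the elliptic curve $w^2=z^3-z$, with origin $o$ and function field $K$. Let $T=K[x_1,x_2,u_1,u_2]$, graded by total degree. Call a linear system over $T$ \emph{admissible} if it has $O(1)$ equations and unknowns, its entries have degree $O(D)$ in $x_1,x_2$ and $O(1)$ in $u_1,u_2$, and their coefficients lie in a finite dimensional $\CC$-subspace of $K$ independent of $D$.

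\emph{Step 1: diagonal operators from curves.} Suppose we are given the following data, independent of $D$:
\begin{itemize}
\item a smooth projective curve $C$ over $K$, with line bundles $\cL,\cM,\cN$;
\item sections $x_1,x_2$ of $\cL$ and $u_1,u_2$ of $\cM$, each pair without common zeros;
\item $K$-points $p,q$ with $x_2(p)=u_2(p)=0$ and $x_1(q)=u_1(q)=0$, and trivializations of $\cN$ at $p$ and $q$.
\end{itemize}
Assume that, for each $j\geq0$, the space $H^0(\cN\otimes\cL^{-j}\otimes\cM^j)$ is spanned by one section $g_j$, which vanishes at neither $p$ nor $q$. Set
\[
\lambda_j=\frac{(g_jx_1^j/u_1^j)(p)}{(g_jx_2^j/u_2^j)(q)}\in K^*.
\]
The sections define a morphism $C\to\mathbb P^1\times\mathbb P^1$, so $\Omega=\bigoplus_{i,l\geq0}H^0(\cN\otimes\cL^i\otimes\cM^l)$ is a finitely generated graded $T$-module. Evaluation at $p$ and $q$ gives $T$-linear maps $\epsilon_p\colon\Omega\to T/(x_2,u_2)$ and $\epsilon_q\colon\Omega\to T/(x_1,u_1)$. Consider the conditions
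\[
x_2^Dg'=x_1^Dg'',\qquad v=\epsilon_p(g'),\qquad v'=\epsilon_q(g''),\qquad\text{with }g',g''\in\Omega.
\]
Written in terms of a fixed presentation of $\Omega$, they form a homogeneous admissible system. In degree $D$, the solutions of the first equation are $(g',g'')=(x_1^Dg,x_2^Dg)$, with $g$ in the $K$-span of $g_0,\ldots,g_D$. So in this degree the system describes exactly the pairs
\begin{equation}\label{eq diagonal}
v=\sum_{j=0}^D\lambda_j\gamma_j\,x_1^{D-j}u_1^j,\qquad v'=\sum_{j=0}^D\gamma_j\,x_2^{D-j}u_2^j\qquad(\gamma_j\in K).
\end{equation}

For example, take $C=\mathbb P^1$, $\cL=\cM=\cO(1)$ and $\cN=\cO$, with $u_1=\mu^{-1}x_1$ and $u_2=x_2$. This gives $\lambda_j=\mu^j$ for any fixed $\mu\in\CC^*$. We compose \eqref{eq diagonal} with the inverse of the case $\mu=1$. Thus, for any data as above, the operator $x_1^{D-j}u_1^j\mapsto\lambda_jx_1^{D-j}u_1^j$ on $K[x_1,u_1]_D$ is described by a homogeneous admissible system. Let $\Lambda$ be this operator for $\lambda_j=2^j$.

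\emph{Step 2: the elliptic curve.} Let $C=\cE_K$, and let $\eta\in\cE(K)$ be the generic point. Choose a torsion point $p\neq o$ and a non-torsion point $q$ in $\cE(\CC)$. Take $\cL=\cO(2o)$, $\cM=\cO(o+\eta)$ and $\cN=\cO(o)$, the last trivialized by its canonical section. Let $x_2,u_2$ be nonzero sections vanishing at $p$, and $x_1,u_1$ nonzero sections vanishing at $q$. Their second zeros are $-p$, $\eta-p$, $-q$ and $\eta-q$ in the group law, so neither pair $x_1,x_2$ nor $u_1,u_2$ has a common zero.

The bundle $\cN\otimes\cL^{-j}\otimes\cM^j$ has degree one, and the zero of its section $g_j$ is the point $[j]\eta$. Hence Step 1 applies. Write $\theta_j$ for the resulting $\lambda_j$, write $\Delta$ for the corresponding operator, and set $\theta=\theta_0\theta_1\cdots\theta_D\in K$.

We estimate the degree of $\theta$ as a rational function on $\cE$. Specialize $\eta$ to $\eta_0\in\cE(\CC)$. Outside a finite set $\Sigma$ independent of $j$, the sections $u_1,u_2$ specialize to sections with $u_1(p)\neq0$ and $u_2(q)\neq0$. By cohomology and base change, a suitable $K$-multiple of $g_j$ specializes to a section whose only zero is $[j]\eta_0$. If $\eta_0\notin\Sigma$ is torsion, then $[j]\eta_0\neq q$. So every $\theta_j$ is regular at $\eta_0$, and it vanishes there if $[j]\eta_0=p$. For $j\geq1$ this equation has $j^2$ solutions, all torsion. Therefore
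\begin{equation}\label{eq height}
\deg(\theta)\geq\sum_{j=1}^D(j^2-|\Sigma|)\geq D^3/3-O(D).
\end{equation}

\emph{Step 3: multiplying the eigenvalues.} Consider the following equations, with unknowns $a,b\in K$ and $f,v,v'\in K[x_1,u_1]_D$:
\[
\Lambda f=2^Df,\qquad u_1v-x_1\Delta v=u_1f-x_1^{D+1}b,\qquad u_1v'-x_1v'=u_1f-x_1^{D+1}a .
\]
The first says that $f=\gamma u_1^D$ with $\gamma\in K$. Writing $v=\sum_jv_jx_1^{D-j}u_1^j$, the second says that $v_D=\gamma$, $v_{j-1}=\theta_jv_j$ and $b=\theta_0v_0$. Thus $b=\theta\gamma$, and in the same way the third gives $a=\gamma$.

These equations form one graded component of a homogeneous admissible system. This component only involves polynomials of degree at most $2D<E$, so it is unchanged if we work modulo $Q$. The other components contribute to $a$ and $b$ only elements of $(x_1,x_2,u_1,u_2)$. Allowing arbitrary such elements to be added, we obtain an admissible system of congruences modulo $Q$ which defines the relation $b\equiv\theta a\bmod(x_1,x_2,u_1,u_2)$.

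\emph{Step 4: two substitutions.} The map $u_i\mapsto y_i^D$ is flat. After this substitution, our system defines multiplication by $\theta$ modulo $\q=(x_1,x_2,y_1^D,y_2^D)$. We can therefore express the condition
\[
y_2^{D-1}a-y_1^{D-1}b\in\q+(y_2-\theta y_1).
\]
The quotient by the ideal on the right is $K[y_1]/(y_1^D)$, so this condition is equivalent to $b\equiv\theta^{D-1}a\bmod(x_1,x_2,y_1,y_2)$.

Next let $K'$ be the function field of the curve $w^2=z^{3D}-z^D$. The substitution $z\mapsto z^D$ makes $K'$ an extension of $K$ of degree $D$. Extend the system to $K'$, expand all unknowns and equations in the basis $1,w$ of $K'$ over $\CC(z)$, and clear denominators. By admissibility, the new entries have degree $O(D)$. We obtain a definable module $V\subseteq A^4$ whose image modulo $(x_1,x_2,y_1,y_2)$ spans the $\CC(z)$-vector space
\[
\{(a_0,a_1,b_0,b_1)\mid b_0+b_1w=\theta^{D-1}(a_0+a_1w)\}.
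\]
Suppose that $V$ is generated in degrees at most $\nu$. Some generator has nonzero image, so $\theta^{D-1}=(b_0+b_1w)/(a_0+a_1w)$ with $a_i,b_i\in\CC[z]$ of degree at most $\nu$. In $K'$ the functions $z$ and $w$ have degrees $2$ and $3D$, so this quotient has degree at most $4\nu+6D$. On the other hand, $\theta^{D-1}$ has degree $D(D-1)\deg(\theta)$ in $K'$. By \eqref{eq height}, we conclude that $\nu\geq D^5/12-O(D^4)$.
\end{proof}

Let $\alpha(n)$ be the infimum of the numbers $a$ such that all ideals of $\CC[x_1,\ldots,x_n]$ generated in degree at most $D$ have regularity $O(D^a)$. We have proved that
\[
2\cdot3^{\lfloor(n-4)/3\rfloor}\leq\alpha(n)\leq F_{n-1}\qquad\text{for }n\geq4,
\]
and that $\alpha(n)=F_{n-1}$ for $n=4,5,6$. The following remains open.

\begin{question}
What is the growth rate of $\alpha(n)$? In particular, what is $\alpha(7)$, which lies between $6$ and $8$?
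\end{question}

\end{document}
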